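\documentclass[12pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inv}{{\rm Inv}}
\newcommand{\sn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Three-dimensional tiles and almost periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a finite set which tiles $\Z^3$ by translations.
It is now known that $F$ need not admit a periodic tiling.
We prove that $F$ always admits an almost periodic one.
This tiling is a limit, in density, of periodic sets. Its diffraction measure is purely atomic and is carried by $\Q^3$.
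More precisely, $F$ tiles $\Z^3$ if and only if it tiles the profinite completion of $\Z^3$ measurably.
Thus the periodic tiling conjecture holds in dimension three once crystals are defined by their diffraction.
\end{abstract}

\section*{Introduction}

Since the discovery of quasicrystals \cite{SBGC}, a solid is called a crystal when its diffraction pattern is made of sharp peaks, whether or not it is periodic.
Gou\'er\'e \cite{Gouere} identified the uniformly discrete sets with such a pattern: they are the almost periodic ones, for a distance of Besicovitch type.
This describes the order present in a crystal. It leaves open which local constraints are compatible with that order.
The simplest constraint is that translates of a single shape fill space without overlapping.
The periodic tiling conjecture asserted that such a shape can always be arranged periodically.
It has been disproved, first in large dimension and recently in dimension three.
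One is left to ask whether a shape that tiles can always be arranged into a crystal in the wider sense.
We prove that the answer is yes for tiles of $\Z^3$.

Section~\ref{s.1} introduces limit-periodic sets and contains the statement of the main theorem.
In Section~\ref{s.2}, we gather the ergodic theory that we need.
In Section~\ref{s.3}, we show that a family of processes, each of which is polynomial along a hyperplane, can be replaced by a limit-periodic family with the same joint law at one point.
In Section~\ref{s.4}, we reduce tilings of $\Z^3$ to this situation.

\section{Limit-periodic sets and tilings}\label{s.1}

\subsection{Limit-periodic sets}

Write $\T=\R/\Z$ and $e(t)=\exp(2\pi i t)$.
Let $K=\varprojlim(\Z/M\Z)^d$ be the profinite completion of $\Z^d$, and let $m$ be its Haar probability measure.
The characters of $K$ are the maps $\kappa\mapsto e(\chi\cdot\kappa)$ with $\chi\in(\Q/\Z)^d$.
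For a Borel set $E\subset K$ and for $\kappa\in K$, define
$$
A(E,\kappa)=\{x\in\Z^d:\kappa+x\in E\}.
$$
This is a cut-and-project set with profinite internal space, as in \cite{BMS}, whose window is only assumed to be measurable.

A subset of $\Z^d$ is periodic if it is invariant under $M\Z^d$ for some $M\ge1$.
Call $A\subset\Z^d$ limit-periodic if, for all $\varepsilon>0$, it differs from a periodic set by a set of upper density at most $\varepsilon$.
Densities are computed along the balls $B_R$ centered at the origin.
The autocorrelation $\gamma$ of $A$ is the vague limit of $|B_R|^{-1}\sum_{x,y\in A\cap B_R}\delta_{y-x}$, and $\widehat\gamma$ is its diffraction measure \cite{Hof}.
The set $A$ is a Patterson set if $\gamma$ exists and $\widehat\gamma$ is purely atomic.

\begin{prop}\label{p.lp}
For almost all $\kappa$, the set $A(E,\kappa)$ is a limit-periodic Patterson set, with
$$
\widehat\gamma=\sum_{k\in\Q^d}\big|\widehat{1_E}(k \bmod \Z^d)\big|^2\,\delta_k .
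$$
\end{prop}

\begin{proof}
Choose clopen sets $E_n$ with $m(E\Delta E_n)\to0$. The sets $A(E_n,\kappa)$ are periodic.
By the ergodic theorem, for almost all $\kappa$, the set $A(E,\kappa)\Delta A(E_n,\kappa)$ has density $m(E\Delta E_n)$, and $\gamma$ exists with
$$
\gamma(\{x\})=m(E\cap(E-x))=\sum_\chi|\widehat{1_E}(\chi)|^2e(\chi\cdot x).
$$
The Poisson summation formula gives $\widehat\gamma$.
\end{proof}

Limit-periodic sets are almost periodic for the pseudo-metric given by the upper density of the symmetric difference, so the purely atomic nature of $\widehat\gamma$ is also a case of the criterion of \cite{Gouere}.

\subsection{Tilings}

Let $F\subset\Z^d$ be finite. A set $A\subset\Z^d$ is a tiling by $F$ if $1_F*1_A=1$. If there is such a set, we say that $F$ tiles $\Z^d$.
Our main result is the following.

\begin{theorem}\label{t.main}
Let $F\subset\Z^3$ be finite. The following assertions are equivalent:
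\begin{enumerate}
\item $F$ tiles $\Z^3$.
\item There is a Borel set $E\subset K$ such that the sets $E+f$, $f\in F$, partition $K$ up to a null set.
\item $F$ admits a tiling which is a limit-periodic Patterson set, with diffraction measure carried by $\Q^3$.
\end{enumerate}
\end{theorem}

Under Assertion~2, $A(E,\kappa)$ is a tiling for almost all $\kappa$, so Proposition~\ref{p.lp} gives Assertion~3. Assertion~3 contains Assertion~1.
Sections~\ref{s.2} to~\ref{s.4} are devoted to the remaining implication.

\begin{cor}
If a finite union of cubes of the unit grid tiles $\R^3$ by translations, then it admits a tiling whose set of translations is a Patterson set.
\end{cor}

\begin{proof}
Suppose that the translates of $F+[0,1)^3$ by the points $a$ of some set tile $\R^3$. For almost all $t$, each point of $\Z^3+t$ is covered exactly once. Hence the points $\lceil a-t\rceil$ form a tiling of $\Z^3$ by $F$, and Theorem~\ref{t.main} applies.
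\end{proof}

The periodic tiling conjecture \cite{LW} asks for a clopen set $E$ in Assertion~2.
It is proved in \cite{Newman} for $d=1$ and in \cite{Bhatta} for $d=2$. See also \cite{GT1}.
Greenfeld and Tao disproved it for large $d$ \cite{GT2}, and a counterexample in $\Z^3$ is given in the preprint \cite{OAI}.
For that tile, the word limit-periodic in Theorem~\ref{t.main} cannot be replaced by periodic.
The counterexample of \cite{GT2} is built from $p$-adic functions. Theorem~\ref{t.main} shows that, in dimension three, a tile can never exclude order of this profinite kind.
Measurable tilings of other actions of $\Z^d$ are studied in \cite{GGRT}.
To our knowledge, it was not known that every tile of $\Z^3$ admits a tiling with purely atomic diffraction.

One cannot ask that all tilings be Patterson sets. For $F=\{0,(1,0,0)\}$, the rows can be shifted independently at random, which produces diffuse scattering.
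It is also essential that there is only one tile, since finite sets of Wang tiles can force weakly mixing substitution systems \cite{Mozes}.

\section{Dynamical systems}\label{s.2}

\subsection{Generalities}

A \emph{system} is a standard probability space $(X,\mu)$ with a measure-preserving action $(T^x)_{x\in\Z^d}$ and a measurable map $\pi:X\to K$ such that $\pi\circ T^x=\pi+x$.
It need not be ergodic. The law of $\pi$ is $m$. More generally, $\pi$ is independent of any invariant variable, because $\Z^d$ is dense in $K$.
For a subgroup $H$ of $\Z^d$, let $\Inv(H)$ be the $\sigma$-algebra of $H$-invariant events.
The subgroup $H$ is saturated if $\Z^d/H$ has no torsion.
A \emph{line} is a saturated subgroup of rank $1$, and a \emph{hyperplane} is a saturated subgroup of rank $d-1$.

A map from $\Z^k$ to an abelian group is polynomial of degree less than $N$ if all its $N$-fold differences vanish.
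A polynomial map $p:\Z^k\to\T$ is the reduction modulo $1$ of a real polynomial.
It is periodic if and only if the non-constant coefficients are rational, that is, if and only if $p-p(0)$ takes its values in $\Q/\Z$.
Otherwise, by Weyl's theorem, $e(p)$ has mean zero on $M\Z^k$ for every $M\geq1$.
A variable $W:X\to\T^n$ is \emph{polynomial along $H$} if there is $N$ such that, for almost all $\omega$, the map $h\mapsto W(T^h\omega)$ is polynomial of degree less than $N$ on $H$.

\begin{lemma}\label{l.select}
Let $(\pi,U,V)$ be a random variable, where $\pi$ has values in $K$, and $U$ and $V$ have values in standard Borel spaces.
Assume that $(\pi+h,U,V)$ has the law of $(\pi,U,V)$ for all $h$ in a subgroup $H$ of $\Z^d$.
Let $t$ be uniform on $[0,1]$ and independent of $(\pi,U)$.
Then there is a Borel map $\Phi$ such that $(\pi,U,\Phi(\pi,U,t))$ has the law of $(\pi,U,V)$, and $\Phi(\pi+h,U,t)=\Phi(\pi,U,t)$ a.s.\ for all $h\in H$.
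\end{lemma}

\begin{proof}
We may assume that $V$ is real. By uniqueness of disintegration, the conditional laws of $V$ given $(\pi,U)=(\kappa,u)$ and given $(\pi,U)=(\kappa+h,u)$ agree for almost all $(\kappa,u)$. Let $\Phi(\kappa,u,\cdot)$ be the quantile function of this law.
\end{proof}

\begin{lemma}\label{l.index}
Let $H$ be saturated, and let $f$ be a complex function on a system which is invariant under a subgroup of finite index of $H$.
Then $f$ is a Borel function of $\pi$ and of finitely many $H$-invariant variables.
\end{lemma}

\begin{proof}
Choose $M$ such that $f$ is $MH$-invariant. For $\alpha\in(\Z/M\Z)^d$, the function $f_\alpha=\sum_{h\in H/MH}(f1_{\pi\equiv\alpha})\circ T^h$ is $H$-invariant.
As $H/MH$ embeds in $(\Z/M\Z)^d$, we have $f=f_\alpha$ on the event $\pi\equiv\alpha$.
\end{proof}

\subsection{Seminorms}

Let $f$ be bounded, and set $\Delta_hf=(f\circ T^h)\,\overline f$.
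The box seminorms are defined by $\sn f_H=\|\E(f|\Inv(H))\|_2$ and
$$
\sn f_{H_1,\dots,H_r}^{2^r}=\underset{h\in H_r}{\rm Av}\ \sn{\Delta_hf}_{H_1,\dots,H_{r-1}}^{2^{r-1}},
$$
where ${\rm Av}$ is the limit of the averages over large cubes.
They are translation invariant seminorms, lying between $|\int f|$ and $\|f\|_{2^r}$.
They do not depend on the order of the subgroups, and they do not decrease when a subgroup is appended to the list \cite{Host,TZ}.
We write $H^N$ for $N$ copies of $H$.
A \emph{phase along $H$} of degree less than $N$ is a function $\varphi$ of modulus one such that $\Delta_{h_1}\cdots\Delta_{h_N}\varphi=1$ for all $h_1,\dots,h_N\in H$.
We use three consequences of the definition.
\begin{enumerate}
\item[(S1)] If $H$ occurs $N$ times in the list, multiplication by a phase along $H$ of degree less than $N$ does not change the seminorm.
\item[(S2)] If $f$ is $H$-invariant, replacing $H_i$ by $H_i+H$ does not change the seminorm of $f$. To see this, put $H_i$ first in the list.
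\item[(S3)] If $H$ has finite index in $\Z^d$ and $N\geq2$, then $\sn f_{H^N}\le C\sn f_{(\Z^d)^N}$. Indeed, the average over the last subgroup has nonnegative terms, so one can replace the copies of $H$ one at a time.
\end{enumerate}

\subsection{Nilsystems}

A nilsystem is a quotient $B=G/\Gamma$ of a nilpotent Lie group by a cocompact lattice, on which $\Z^d$ acts by commuting left translations.
The following theorem is due to Host and Kra \cite{HK} for $d=1$. For general $d$, see \cite{Griesmer,CS}.

\begin{theorem}\label{t.hk}
An ergodic system has a factor ${\cal Z}$, generated by countably many factors isomorphic to nilsystems, such that $\E(f|{\cal Z})=0$ if and only if $\sn f_{(\Z^d)^s}=0$ for all $s$.
\end{theorem}

The factor ${\cal Z}$ contains the eigenfunctions, so $\pi$ is ${\cal Z}$-measurable.
The seminorms can be computed in any factor. Hence $\E(\cdot|{\cal Z})$ preserves $L^\infty({\cal Y})$ for every factor ${\cal Y}$.

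We also use two standard facts on nilsystems.
First, every orbit closure is minimal and uniquely ergodic \cite{Leibman}.
Second, let $G$ be $s$-step nilpotent, and let $G_s$ be the last term of its lower central series.
The compact abelian Lie group $A=G_s/(G_s\cap\Gamma)$ acts freely on $B$ and commutes with $\Z^d$, and $B/A$ is a nilsystem of step $s-1$.
The parallelepipeds of dimension $s+1$ form a closed subset of $B^{\{0,1\}^{s+1}}$, which contains all the points $(T^{\epsilon_1h_1+\dots+\epsilon_{s+1}h_{s+1}}b)_\epsilon$.
Two parallelepipeds with the same image in $B/A$ differ by an element of $A^{\{0,1\}^{s+1}}$ whose alternating sum is zero \cite[Chapter 12]{HKbook}.

If $\Z^d$ acts continuously on a compact space $Y$, let ${\cal N}(Y)\subset Y^{\Z^d}$ be the closure of the set of maps $x\mapsto T^{rx}y$, with $r\in\Z$ and $y\in Y$.
This set is stable under translations and integer dilations of the variable $x$.
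By the second fact, two elements of ${\cal N}(B)$ with the same image in $B/A$ differ by a polynomial map $\Z^d\to A$.

\begin{prop}\label{p.tower}
The factor ${\cal Z}$ is isomorphic to the inverse limit $(Y,\mu_Y)$ of uniquely ergodic actions on compact metric spaces $Y_0\leftarrow Y_1\leftarrow\cdots$, where $Y_0$ is a point and, for all $k\ge1$:
\begin{enumerate}
\item $Y_{k-1}$ is the quotient of $Y_k$ by a free action of a compact abelian Lie group $U_k$, which commutes with $\Z^d$.
\item Two elements of ${\cal N}(Y_k)$ with the same image in $Y_{k-1}$ differ by a polynomial map $\Z^d\to U_k$.
\end{enumerate}
\end{prop}

\begin{proof}
List the nilsystems of Theorem~\ref{t.hk} and their successive quotients as $B_1,B_2,\dots$, in such a way that $B_k/A_k$ is trivial or comes before $B_k$.
Let $Y_k$ be the support of the image of $\mu$ in $B_1\times\dots\times B_k$.
As $\mu$ is ergodic, $Y_k$ is an orbit closure in a nilsystem. It is therefore minimal and uniquely ergodic.
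Two points of $Y_k$ above the same point of $Y_{k-1}$ differ by some $u\in A_k$. The minimal sets $uY_k$ and $Y_k$ then meet, so they are equal.
Take $U_k=\{u\in A_k:uY_k=Y_k\}$. The second assertion follows from the corresponding one for $B_k$.
\end{proof}

\section{Polynomial variables}\label{s.3}

Throughout this section, $X$ is an ergodic system and $P_1,\dots,P_l$ are distinct hyperplanes.
For each $j$, the variable $W_j:X\to\T^{n_j}$ is polynomial along $P_j$. We fix a common bound $N\ge2$ for the degrees and write $W=(W_1,\dots,W_l)$.
A \emph{symmetry} of $W_j$ is a pair $(i,h)$, with $h\in P_j$, such that the $i$-th coordinate of $W_j$ is invariant under $T^h$.

\begin{theorem}\label{t.replace}
There are a standard probability space $(\Xi,\lambda)$ and Borel maps $\wt W_j:K\times\Xi\to\T^{n_j}$ such that:
\begin{enumerate}
\item Under $m\otimes\lambda$, the variable $(\kappa,\wt W_1,\dots,\wt W_l)$ has the law of $(\pi,W_1,\dots,W_l)$.
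\item For every symmetry $(i,h)$ of $W_j$, the $i$-th coordinate of $\wt W_j$ is a.e.\ invariant under $(\kappa,\xi)\mapsto(\kappa+h,\xi)$.
\end{enumerate}
\end{theorem}

The point is that $\Z^d$ acts trivially on $\Xi$, so that the new processes are limit-periodic.
The proof has three steps. The $W_j$ interact only through ${\cal Z}$. Random dilations make ${\cal Z}$ limit-periodic. Each $W_j$ can then be modified separately.

\subsection{Conditional independence}

The first step is an instance of the concatenation phenomenon of Tao and Ziegler \cite{TZ}. It has a short direct proof in our case.

\begin{lemma}\label{l.indep}
The variables $W_1,\dots,W_l$ are independent conditionally on ${\cal Z}$.
\end{lemma}

\begin{proof}
All phases in this proof have degree less than $N$.
The linear span ${\cal A}$ of the phases along $P_1$ is a translation invariant algebra, stable under conjugation. Let ${\cal Y}$ be the factor it generates.
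Let $f\in L^\infty({\cal Y})$ with $|f|\le1$. Let $H$ be a subgroup such that $P_1+H$ has finite index, and let ${\bf H}$ be a list of $r$ subgroups. We claim that
\begin{equation}\label{e.conc}
\sn f_{(\Z^d)^N,{\bf H}}=0\quad\Longrightarrow\quad\sn f_{H,{\bf H}}=0 .
\end{equation}
For ${\bf h}=(h_1,\dots,h_r)$, set $g=\Delta_{h_1}\cdots\Delta_{h_r}f$ and $g_H=\E(g|\Inv(H))$.
If $\varphi$ is a phase along $P_1$, then
$$
\Big|\int\overline\varphi\,g_H\Big|\le\sn{g_H}_{P_1^N}=\sn{g_H}_{(P_1+H)^N}\le\sn g_{(P_1+H)^N}\le C\sn g_{(\Z^d)^N}.
$$
We used in turn (S1), (S2), the fact that $g_H$ is a limit of averages of translates of $g$, and (S3).
Given $\varepsilon>0$, choose $f'\in{\cal A}$ with $|f'|\le1$ and $\|f-f'\|_2\le\varepsilon$.
Then $\Delta_{h_1}\cdots\Delta_{h_r}f'$ is within $2^r\varepsilon$ of $g$ in $L^2$. It is a linear combination of phases along $P_1$, and the sum of the moduli of its coefficients is bounded independently of ${\bf h}$. Hence
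$$
\|g_H\|_2^2=\int\overline g\,g_H\le2^r\varepsilon+C_\varepsilon\sn g_{(\Z^d)^N}.
$$
Average over ${\bf h}$. Under the hypothesis of (\ref{e.conc}), the last term has average zero. Letting $\varepsilon\to0$ proves the claim.

Now let $\varphi_j$ be a character of $\T^{n_j}$ composed with $W_j$. This is a phase along $P_j$.
The function $f=(\varphi_1-\E(\varphi_1|{\cal Z}))/2$ is ${\cal Y}$-measurable, and $\sn f_{(\Z^d)^s}=0$ for all $s$.
For $j\geq2$, the subgroup $P_1+P_j$ has finite index. By (S1) and repeated use of (\ref{e.conc}), for all $s$,
$$
\sn{f\varphi_2\cdots\varphi_l}_{(\Z^d)^s}\le\sn{f\varphi_2\cdots\varphi_l}_{(\Z^d)^s,P_2^N,\dots,P_l^N}=\sn f_{(\Z^d)^s,P_2^N,\dots,P_l^N}=0 .
$$
Therefore $\E(\varphi_1\cdots\varphi_l|{\cal Z})=\E(\varphi_1|{\cal Z})\,\E(\varphi_2\cdots\varphi_l|{\cal Z})$. We conclude by induction on $l$.
\end{proof}

\subsection{Dilations}

We keep the notation of Proposition~\ref{p.tower}.

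\begin{lemma}\label{l.dilate}
Let $\zeta\in{\cal N}(Y_k)$, and assume that its image in $Y_{k-1}$ is $M\Z^d$-periodic.
There are positive integers $r_i\equiv1$ modulo $M\,i!$ such that the maps $x\mapsto\zeta(r_ix)$ converge pointwise to a periodic map.
\end{lemma}

\begin{proof}
Let $\sigma:\Z^d\to Y_k$ be an $M\Z^d$-periodic map with the same image as $\zeta$ in $Y_{k-1}$. Write $\zeta=u\cdot\sigma$ with $u:\Z^d\to U_k$.
For $h\in M\Z^d$, the maps $\zeta(\cdot+h)$ and $\zeta$ have the same image in $Y_{k-1}$, so $u(\cdot+h)-u$ is polynomial.
Taking for $h$ the vectors of a basis of $M\Z^d$, we see that $u$ is polynomial on each coset of $M\Z^d$.

Embed $U_k$ in a torus. On each coset, each coordinate of $u$ is a real polynomial $\sum_\beta c_\beta x^\beta$ modulo $1$.
There are finitely many coefficients $c_\beta$ in all. Choose $\theta_1,\dots,\theta_p$ such that $1,\theta_1,\dots,\theta_p$ are rationally independent and each $c_\beta$ is a rational number $c_\beta^0$ plus an integer combination of the $\theta_a$.
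Let $s$ bound the degrees. By Weyl's theorem, the vector $(r^b\theta_a)_{a\le p,\,1\le b\le s}$ is equidistributed modulo $1$ along any arithmetic progression of integers $r$.
So we can choose $r_i\equiv1$ modulo $M\,i!$ along which this vector tends to $0$ modulo $1$.
The points $x$ and $r_ix$ lie in the same coset. Thus $\sigma(r_ix)=\sigma(x)$, and the coordinates of $u(r_ix)$ tend to $c_0+\sum_{\beta\ne0}c_\beta^0x^\beta$ modulo $1$. This limit is periodic.
\end{proof}

Periodic substitutes for orbits in nilmanifolds also appear in \cite{CSi,Manners}, and averages over dilations in \cite{Fra}.
Here the dilation factor has to depend on the orbit, and we must check that the law of the process at one point is unchanged.

\begin{prop}\label{p.round}
There is a system $(\Omega,\pi')$ with a $\Z^d$-invariant variable $\xi_0$ and variables $W'_j$ such that:
\begin{enumerate}
\item $(\pi',W'_1,\dots,W'_l)$ has the law of $(\pi,W_1,\dots,W_l)$.
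\item $W'_j$ is polynomial along $P_j$ and has all the symmetries of $W_j$.
\item The $W'_j$ are independent conditionally on $(\pi',\xi_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in Y$, let $\nu_y$ be the conditional law of $(\pi,W)$ given that the image of $\omega$ in $Y$ is $y$.
Let $\Omega$ be the compact space of paths $(z_x,\kappa_x,w_x)_{x\in\Z^d}$ with values in $Y\times K\times\prod_j\T^{n_j}$.
Denote by $z^k$ the image of the path $z$ in $Y_k$.
Let ${\cal C}$ be the set of probability laws on $\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] For all $k\ge1$, $z^k\in{\cal N}(Y_k)$ a.s., and the law of $z^k$ is invariant under the diagonal action of $U_k$.
\item[(b)] For all $x$, the conditional law of $(\kappa_x,w_x)$ given the whole path $z$ is $\nu_{z_x}$.
\item[(c)] Almost surely, for all $j$, the $j$-th component of $w$ is polynomial of degree less than $N$ on each coset of $P_j$, and it has the symmetries of $W_j$.
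\end{enumerate}
The invariant measure of $Y_k$ is the only $U_k$-invariant lift of that of $Y_{k-1}$. So (a) implies, by induction on $k$, that each $z_x$ has law $\mu_Y$.

The set ${\cal C}$ is convex and invariant under translations. It is also weakly closed. This is clear for (a) and (c).
Property (b) says that $\E[g(\kappa_x,w_x)\Psi(z)]=\E[\nu_{z_x}(g)\Psi(z)]$ for continuous $g$ and $\Psi$.
It passes to the limit because $z_x$ has the fixed law $\mu_Y$, and $y\mapsto\nu_y(g)$ can be approximated in $L^1(\mu_Y)$ by continuous functions.

We construct laws ${\bf P}_k\in{\cal C}$ under which $\kappa_x=\kappa_0+x$ and $z^k$ is a.s.\ periodic.
Let ${\bf P}_0$ be the law of the path obtained by following the orbit of a $\mu$-distributed point.
Assume that ${\bf P}_{k-1}$ is given. Fix a $U_k$-invariant metric $\delta$ on $Y_k$, and let $M$ be the least period of $z^{k-1}$.
By Lemma~\ref{l.dilate}, there is a least integer $M'\ge1$ with the following property: for every $i$, some positive $r\equiv1$ modulo $M\,i!$ satisfies
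\begin{equation}\label{e.near}
\delta\big(z^k_{r(x+M'x')},z^k_{rx}\big)\le1/i\qquad\mbox{for all }x,x'\in\{-i,\dots,i\}^d .
\end{equation}
Let $r_i$ be the least such $r$. It is a Borel function of $z^k$, and it is unchanged by the action of $U_k$.

The law of the dilated path $(z_{r_ix},\kappa_{r_ix},w_{r_ix})_x$ belongs to ${\cal C}$.
Indeed, the levels below $k$ are not modified, since $r_i\equiv1$ modulo $M$.
For $k'\ge k$, the integer $r_i$ is a $U_{k'}$-invariant function of $z^{k'}$, so the dilation commutes with $U_{k'}$. This gives (a).
Property (b) persists because $r_i$ is a function of $z$. Property (c) is stable under dilations.

Let ${\bf P}_k$ be a weak limit point of these laws as $i\to\infty$.
Since $r_i\equiv1$ modulo $i!$, we have $\kappa_x=\kappa_0+x$ under ${\bf P}_k$.
Since $M'$ is a.s.\ finite and does not depend on $i$, (\ref{e.near}) shows that $z^k$ is a.s.\ periodic under ${\bf P}_k$.
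The law of $z^{k-1}$ is the same under ${\bf P}_k$ and ${\bf P}_{k-1}$.

Take a limit point of the ${\bf P}_k$, average its translates over large cubes, and take a limit point again.
The event that $z^k$ has a given period is closed and translation invariant.
We thus get a stationary law in ${\cal C}$ under which $\kappa_x=\kappa_0+x$ and every $z^k$ is a.s.\ periodic.
Set $\pi'=\kappa_0$ and $W'=w_0$. Assertions 1 and 2 follow from (b) and (c).

Each $z^k$ extends to a locally constant map on $K$. Let $\xi_0$ be the sequence of maps $\kappa\mapsto z^k_{\kappa-\kappa_0}$, for $k\geq1$. It is invariant under translations.
The pair $(\pi',\xi_0)$ determines $z$. Conversely, $z$ a.s.\ determines $\kappa_0$, because $\pi$ is ${\cal Z}$-measurable, and so it determines $\xi_0$.
Hence the conditional law of $W'$ given $(\pi',\xi_0)$ is given by $\nu_{z_0}$. By Lemma~\ref{l.indep}, it is a product.
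\end{proof}

\subsection{Proof of Theorem~\ref{t.replace}}

We work in the system $\Omega$ of Proposition~\ref{p.round}. Fix $j$, and write $P$, $n$ and $V$ for $P_j$, $n_j$ and $W'_j$.
For $\omega\in\Omega$, let $p_\omega(h)=V(T^h\omega)$, $h\in P$. Define
$$
\Lambda_\omega=\{b\in\Z^n: b\cdot p_\omega\mbox{ is periodic}\},
$$
and let $S_\omega\subset\T^n$ be the annihilator of this group. It is a $P$-invariant function of $\omega$.

Let ${\cal I}$ be the $\sigma$-algebra generated by the $\Inv(M!\,P)$, $M\geq1$. The variables $\pi'$ and $\xi_0$ are ${\cal I}$-measurable.
By the ergodic theorem and Weyl's theorem, $\E(e(b\cdot V)|\Inv(M!\,P))$ vanishes where $b\notin\Lambda_\omega$. Where $b\in\Lambda_\omega$, it equals $e(b\cdot V)$ for large $M$.
Letting $M\to\infty$, we find that
\begin{equation}\label{e.unif}
\mbox{conditionally on ${\cal I}$, the variable $V$ is uniform on the coset $V+S$.}
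\end{equation}

Let ${\cal G}$ be the countable set of locally constant maps $g:K\to(\Q/\Z)^n$ such that $g_i(\cdot+h)=g_i$ for every symmetry $(i,h)$ of $W_j$.
We claim that, for almost all $\omega$, some $g\in{\cal G}$ satisfies
\begin{equation}\label{e.g}
h\mapsto p_\omega(h)-g(\pi'(\omega)+h)\quad\mbox{is constant modulo $S_\omega$ on $P$.}
\end{equation}
Since $\Q/\Z$ is divisible, there is a group homomorphism $\rho:\T\to\Q/\Z$ which is the identity on $\Q/\Z$.
Apply it to each coordinate of $p_\omega$. The result $p'$ is a polynomial with torsion values, hence a periodic one, and it has the symmetries of $W_j$.
For $b\in\Lambda_\omega$, the number $b\cdot(p_\omega(h)-p_\omega(0))$ is fixed by $\rho$, so it equals $b\cdot(p'(h)-p'(0))$.
Thus $p_\omega-p'$ is constant modulo $S_\omega$.
Let ${\rm pr}:\Z^d\to P$ be a linear projection. The periodic map $p'\circ{\rm pr}$ extends to $K$, and $g(\kappa)=p'\circ{\rm pr}\,(\kappa-\pi'(\omega))$ satisfies (\ref{e.g}).

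Enumerate ${\cal G}$, and let $g_\omega$ be the first element which satisfies (\ref{e.g}). This is a measurable $P$-invariant function of $\omega$.
The coset $V-g_\omega(\pi')+S_\omega$ is $P$-invariant too.
Using an auxiliary uniform variable, on which $\Z^d$ acts trivially, pick a uniform point $c$ in this coset in a $P$-invariant way.
By (\ref{e.unif}), $g_\omega(\pi')+c$ and $V$ have the same conditional law given ${\cal I}$, hence given $(\pi',\xi_0)$.

Apply Lemma~\ref{l.select} to $(\pi',\xi_0,(g_\omega,c))$ and to the subgroup $P$.
We get a pair $(\wt g,\wt c)$, which is a function of $(\kappa,\xi_0,t_j)$ and is a.e.\ invariant under $\kappa\mapsto\kappa+h$ for $h\in P$. Set
$$
\wt W_j(\kappa,\xi_0,t_j)=\wt g(\kappa)+\wt c .
$$
This variable has the symmetries of $W_j$. Its conditional law given $(\kappa,\xi_0)$ is that of $W'_j$ given $(\pi',\xi_0)$.

Finally, let $\lambda$ be the law of $(\xi_0,t_1,\dots,t_l)$, where the $t_j$ are uniform and all these variables are independent.
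Recall that $\pi'$ has law $m$ and is independent of $\xi_0$.
Assertions 1 and 3 of Proposition~\ref{p.round} now give the first assertion of the theorem. \qed

\section{Application: tilings of $\Z^3$}\label{s.4}

From now on $d=3$, hyperplanes are called planes, and $F$ is a tile which contains $0$. Let $q$ be its cardinality.
The set of tilings by $F$ is compact and invariant under translations.
Choose an ergodic invariant measure on its product with $K$. This gives an ergodic system $X$.
Let $a$ be the indicator function of the event that $0$ belongs to the tiling.

\subsection{Two decompositions}

The results of this subsection are essentially known. The dilation lemma goes back to \cite{Tijdeman}, and its use in the following form to \cite{Bhatta,KS,GT1}.

Let $A$ be a tiling, and let $p$ be a prime which does not divide $q$. Modulo $p$,
$$
1_{pF}*1_A\equiv1_F^{*p}*1_A=q^{p-1}\equiv1 .
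$$
So $1_{pF}*1_A\ge1$. The convolution of this function with $1_F$ equals $q$, which forces $1_{pF}*1_A=1$.
By induction on the number of prime factors of $1+qn$,
\begin{equation}\label{e.dil}
\sum_{f\in F}a\circ T^{-(1+qn)f}=1\qquad\mbox{for all }n\ge0 .
\end{equation}

\begin{lemma}\label{l.spec}
There are finitely many nonzero saturated subgroups $H_j$, points $\chi_j\in(\Q/\Z)^3$ and $H_j$-invariant functions $b_j\in L^2(X)$ such that
\begin{equation}\label{e.a}
a=\frac1q+\sum_je(\chi_j\cdot\pi)\,b_j ,
\end{equation}
and such that, for every coset $C$ of $H_j$,
\begin{equation}\label{e.block}
\sum_{f\in F\cap C}e(-\chi_j\cdot f)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{e.dil}), the spectral measure of $a-1/q$ is carried by the points $\theta\in\T^3$ such that $\sum_fe(-(1+qn)\theta\cdot f)=0$ for all $n\geq 0$.
Given such a $\theta$, split $F$ into blocks according to the value of $e(q\theta\cdot f)$.
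Distinct geometric sequences are linearly independent, so the sum of $e(-\theta\cdot f)$ over each block is zero. In particular, no block is a singleton.
Let $H$ be the smallest saturated subgroup containing the differences of points of a same block.
The character $\theta$ is trivial on a subgroup of finite index of $H$, which depends only on the partition. So it agrees on $H$ with a rational character $\chi$, and (\ref{e.block}) holds for $(H,\chi)$.
Only finitely many cosets $\chi+H^\perp$ arise in this way, and they cover the spectrum of $a-1/q$.
Split $a-1/q$ into a sum of functions, each with spectrum in one of these cosets.
A function with spectrum in $\chi+H^\perp$ is the product of $e(\chi\cdot\pi)$ and of an $H$-invariant function.
\end{proof}

The functions $b_j$ with $H_j=\Z^3$ are constant.
Fix a finite set ${\cal L}$ of at least two lines, such that $F$ is contained in their union, every $H_j$ of rank one belongs to ${\cal L}$, and every $H_j$ of rank two contains two lines of ${\cal L}$.
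Let ${\cal P}$ be the set of planes which contain two lines of ${\cal L}$.

Average (\ref{e.dil}) over $n$. The term $f=0$ is $a$. Each other term gives a nonnegative function, invariant under $T^{qf}$.
Grouping these terms by lines, we get
\begin{equation}\label{e.pos}
1-a=\sum_{L\in{\cal L}}\varphi_L,\qquad0\le\varphi_L\le1,
\end{equation}
where $\varphi_L$ is $QL$-invariant for some integer $Q\geq 1$. We choose $Q$ so that $Q\chi_j=0$ for all $j$.

\subsection{Lines and planes}

Theorem~\ref{t.replace} does not apply to variables which are only invariant along lines.
We show that different lines of a tiling interact only through variables attached to planes.
We start with the fractional part of $\varphi_L$. Reduction modulo $1$ is also a key step in the two-dimensional argument of \cite{Bhatta,GT1}.

\begin{lemma}\label{l.mod}
After replacing $X$ by an ergodic extension, there are an integer $M$ and variables $\psi_{L,P,\alpha}:X\to\T$, indexed by $L\in{\cal L}$, by $P\in{\cal P}$ containing $L$, and by $\alpha\in(\Z/M\Z)^3$, with the following properties.
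The variable $\psi_{L,P,\alpha}$ is $L$-invariant and polynomial along $P$. Moreover,
$$
\varphi_L\equiv\psi_L:=\sum_{P\supset L}\psi_{L,P,\,\pi\bmod M}\pmod1 .
$$
\end{lemma}

\begin{proof}
Let $v_L$ be a generator of $L$, and let $N$ be the cardinality of ${\cal L}$.
For $P\supset L$, choose $w_P$ such that $P=L\oplus\Z w_P$.
Fix a typical $\omega$ and set $\Phi_L(x)=\varphi_L(T^x\omega)$ modulo $1$. By (\ref{e.pos}), the sum of the $\Phi_L$ is zero.
Hence $\Phi_L$ is killed by the product, over $L'\ne L$, of the difference operators in the directions $Qv_{L'}$.
Modulo $L$, each $v_{L'}$ is a nonzero multiple of some $w_P$. Let $k$ be a common multiple of all these multiples, for all $L$, and let $M=kQ$.

On a coset of $Q\Z^3$, the function $\Phi_L$ can be viewed as an element of $\T^{\Z^2}$, where $\Z^2=\Z^3/L$.
It is killed by the product of the elements $D_P=([kw_P]-1)^N$ of the group ring $\Z[\Z^2]$.
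This ring is factorial. The $D_P$ are pairwise coprime, because the $w_P$ are pairwise non-parallel modulo $L$.
So the intersection of the ideals $(D_P)$ is $(\prod_P D_P)$.
By Pontryagin duality, the kernel of $\prod_PD_P$ in $\T^{\Z^2}$ is the sum of the compact groups $\ker D_P$ (compare with \cite{KS}).

Consequently, on each coset of $M\Z^3$, the function $\Phi_L$ is a sum over $P\supset L$ of terms of the following kind.
In a basis $(v_L,w_P,w')$ of $\Z^3$, the term does not depend on the first coordinate. For each value of the third coordinate, it is a polynomial of degree less than $N$ in the second one.
Write this polynomial as a real polynomial modulo $1$. This extends it to all integer values of the second coordinate. Extend it by $0$ to the other values of the third coordinate.
The extension is an $L$-invariant function on $\Z^3$, polynomial of degree less than $N$ on each coset of $P$.

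Let ${\cal D}(\omega)$ be the set of families of functions $\Psi_{L,P,\alpha}:\Z^3\to\T$ with these two properties, such that $\Phi_L(x)=\sum_P\Psi_{L,P,\alpha}(x)$ whenever $\pi(\omega)+x\equiv\alpha$ modulo $M$.
We have shown that ${\cal D}(\omega)$ is not empty. It is a coset of a compact group, and ${\cal D}(T^x\omega)$ is its translate by $x$.
The Haar measures of these cosets define an extension of $X$.
Take an ergodic component of it, and set $\psi_{L,P,\alpha}=\Psi_{L,P,\alpha}(0)$.
\end{proof}

Let $\{\psi_L\}\in[0,1)$ be the representative of $\psi_L$. It equals $\varphi_L$, except when $\varphi_L=1$. To deal with this exception, define for $L'\ne L$
$$
\varepsilon_{L,L'}=\sup_{h\in Q(L+L')}1_{\{\varphi_L\circ T^h=1\}} .
$$
Suppose that $\varepsilon_{L,L'}(\omega)=1$. As $\varphi_L$ is $QL$-invariant, $\varphi_L(T^{h}\omega)=1$ for some $h\in QL'$.
By (\ref{e.pos}), $\varphi_{L'}(T^{h}\omega)=0$, that is, $\varphi_{L'}(\omega)=0$.
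Since $\varepsilon_{L,L'}$ is $Q(L+L')$-invariant, $\varphi_{L'}$ vanishes on the whole $Q(L+L')$-orbit of $\omega$. So $\varepsilon_{L',L}(\omega)=0$.

We also need to link the two decompositions of $a$. Set
$$
g_L=\varphi_L+\sum_{j:\,H_j=L}e(\chi_j\cdot\pi)b_j,\qquad g_*=\sum_{j:\,{\rm rank}\,H_j\ge2}e(\chi_j\cdot\pi)b_j .
$$
By (\ref{e.a}) and (\ref{e.pos}), $g_*+\sum_Lg_L=1-1/q$.
So the $QL$-invariant function $g_L$ is a sum of functions, each of which is $QL'$-invariant for some $L'\ne L$.
Its spectrum therefore lies in the union of the groups $(Q(L+L'))^\perp$. We can write $g_L=\sum_{L'\ne L}g_{L,L'}$, where $g_{L,L'}$ is $Q(L+L')$-invariant.

We now collect these variables. Let $P\in{\cal P}$.
By Lemma~\ref{l.index}, the $\varepsilon_{L,L'}$ and $g_{L,L'}$ with $L,L'\subset P$, and the $b_j$ with $H_j=P$, are functions of $\pi$ and of finitely many $P$-invariant variables, among which we include these $b_j$.
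Encode these variables, by a Borel injection, as a single $P$-invariant variable $\eta_P$ with values in $\T$. Set
$$
W_P=\big(\eta_P,(\psi_{L,P,\alpha})_{L,\alpha}\big),\qquad W=(W_P)_{P\in{\cal P}},\qquad W^L=\big(\eta_P,(\psi_{L,P,\alpha})_\alpha\big)_{P\supset L}.
$$
Then $W_P$ is polynomial along $P$, and $W^L$ is $L$-invariant.
Let $y_L$ be an $L$-invariant variable which consists of the $b_j$ with $H_j=L$ and of the variables given by Lemma~\ref{l.index} for $\varphi_L$.

The right-hand side of (\ref{e.a}) is a Borel function $\Theta(\pi,W,(y_L)_L)$.
The next proposition says that it keeps its values in $\{0,1\}$ however the lines are coupled.

\begin{prop}\label{p.glue}
Let $(\wt\pi,\wt W,(\wt y_L)_L)$ be a random variable. Assume that $(\wt\pi,\wt W)$ has the law of $(\pi,W)$ and that, for each $L$, $(\wt\pi,\wt W^L,\wt y_L)$ has the law of $(\pi,W^L,y_L)$.
Then $\Theta(\wt\pi,\wt W,(\wt y_L)_L)\in\{0,1\}$ a.s.
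\end{prop}

\begin{proof}
The following almost sure relations involve only $(\pi,W^L,y_L)$:
$$
\varphi_L\in\{\{\psi_L\},1\},\qquad\varphi_L=1\ \Rightarrow\ \varepsilon_{L,L'}=1\mbox{ for all }L'\ne L,\qquad g_L=\sum_{L'\neq L}g_{L,L'} .
$$
The following ones involve only $(\pi,W)$:
$$
\sum_L\{\psi_L\}\in\{0,1\},\qquad\varepsilon_{L,L'}=1\ \Rightarrow\ \{\psi_{L'}\}=\varepsilon_{L',L}=0,\qquad g_*+\sum_{L}\sum_{L'\neq L}g_{L,L'}=1-\frac1q .
$$
All of them therefore hold for the corresponding functions of the new variables, for which we keep the same names.
The last relation of each group gives $\Theta=1-\sum_L\varphi_L$.
If no $\varphi_L$ equals $1$, then $\sum_L\varphi_L=\sum_L\{\psi_L\}$ is $0$ or $1$.
If $\varphi_L=1$, then for each $L'\ne L$ we have $\varepsilon_{L',L}=0$, so that $\varphi_{L'}\ne1$, and so $\varphi_{L'}=\{\psi_{L'}\}=0$. The sum then equals $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}

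Apply Theorem~\ref{t.replace} to the variables $W_P$, $P\in{\cal P}$. We get $\wt W$ on $K\times\Xi$.
Each $\wt\eta_P$ is $P$-invariant, and each $\wt W^L$ is $L$-invariant.

For each $L$, the law of $(\pi,W^L,y_L)$ is invariant under translation of $\pi$ by $L$.
Let $\Phi^L$ be the map given by Lemma~\ref{l.select}. Add an independent uniform variable $t$ to $\Xi$, and set
$$
\wt y_L=\Phi^L(\kappa,\wt W^L,t).
$$
This variable is $L$-invariant, and the hypotheses of Proposition~\ref{p.glue} hold with $\wt\pi=\kappa$.
Let $\wt b_j$ be the function read from $\wt y_L$ if $H_j=L$ is a line, the function read from $\wt\eta_P$ if $H_j=P$ is a plane, and the constant $b_j$ otherwise.

By Fubini's theorem, we can fix a point of $\Xi$ such that the resulting functions on $K$ have the following two properties almost everywhere.
Each $\wt b_j$ is $H_j$-invariant, and
$$
\wt a(\kappa)=\frac1q+\sum_je(\chi_j\cdot\kappa)\,\wt b_j(\kappa)\in\{0,1\}.
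$$
The map $f\mapsto\wt b_j(\kappa-f)$ is constant on each coset of $H_j$. By (\ref{e.block}),
$$
\sum_{f\in F}\wt a(\kappa-f)=1\qquad\mbox{for almost all }\kappa .
$$
The set $E=\{\wt a=1\}$ thus satisfies Assertion~2. \qed

\bigskip

Theorem~\ref{t.replace} and Lemma~\ref{l.spec} hold in every dimension.
Dimension three is needed because two distinct lines then span a hyperplane.
We do not know whether Theorem~\ref{t.main} holds in $\Z^d$ for $d\ge4$.

\begin{thebibliography}{99}

\bibitem{BMS} M.~Baake, R.~V.~Moody and M.~Schlottmann. Limit-(quasi)periodic point sets as quasicrystals with $p$-adic internal spaces. \emph{J. Phys. A} 31 (1998).

\bibitem{Bhatta} S.~Bhattacharya. Periodicity and decidability of tilings of $\Z^2$. \emph{Amer. J. Math.} 142 (2020).

\bibitem{CSi} P.~Candela and O.~Sisask. Convergence results for systems of linear forms on cyclic groups and periodic nilsequences. \emph{SIAM J. Discrete Math.} 28 (2014).

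\bibitem{CS} P.~Candela and B.~Szegedy. Nilspace factors for general uniformity seminorms, cubic exchangeability and limits. \emph{Mem. Amer. Math. Soc.} 287 (2023).

\bibitem{Fra} N.~Frantzikinakis. The structure of strongly stationary systems. \emph{J. Anal. Math.} 93 (2004).

\bibitem{Gouere} J.-B.~Gou\'er\'e. Quasicrystals and almost periodicity. \emph{Comm. Math. Phys.} 255 (2005).

\bibitem{GGRT} J.~Greb\'ik, R.~Greenfeld, V.~Rozho\v{n} and T.~Tao. Measurable tilings by abelian group actions. \emph{Int. Math. Res. Not.} (2023).

\bibitem{GT1} R.~Greenfeld and T.~Tao. The structure of translational tilings in $\Z^d$. \emph{Discrete Anal.} 2021:16.

\bibitem{GT2} R.~Greenfeld and T.~Tao. A counterexample to the periodic tiling conjecture. \emph{Ann. of Math.} 200 (2024).

\bibitem{Griesmer} J.~T.~Griesmer. \emph{Ergodic averages, correlation sequences, and sumsets}. PhD thesis, The Ohio State University, 2009.

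\bibitem{Hof} A.~Hof. On diffraction by aperiodic structures. \emph{Comm. Math. Phys.} 169 (1995).

\bibitem{Host} B.~Host. Ergodic seminorms for commuting transformations and applications. \emph{Studia Math.} 195 (2009).

\bibitem{HK} B.~Host and B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161 (2005).

\bibitem{HKbook} B.~Host and B.~Kra. \emph{Nilpotent structures in ergodic theory}. American Mathematical Society, 2018.

\bibitem{KS} J.~Kari and M.~Szabados. An algebraic geometric approach to Nivat's conjecture. \emph{Inform. and Comput.} 271 (2020).

\bibitem{LW} J.~C.~Lagarias and Y.~Wang. Tiling the line with translates of one tile. \emph{Invent. Math.} 124 (1996).

\bibitem{Leibman} A.~Leibman. Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold. \emph{Ergodic Theory Dynam. Systems} 25 (2005).

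\bibitem{Manners} F.~Manners. Periodic nilsequences and inverse theorems on cyclic groups. Preprint, 2014.

\bibitem{Mozes} S.~Mozes. Tilings, substitution systems and dynamical systems generated by them. \emph{J. Anal. Math.} 53 (1989).

\bibitem{Newman} D.~J.~Newman. Tesselation of integers. \emph{J. Number Theory} 9 (1977).

\bibitem{OAI} OpenAI. A translational tile with no fully periodic tiling in dimension three. Preprint, github.com/openai/math, 2026.

\bibitem{SBGC} D.~Shechtman, I.~Blech, D.~Gratias and J.~W.~Cahn. Metallic phase with long-range orientational order and no translational symmetry. \emph{Phys. Rev. Lett.} 53 (1984).

\bibitem{TZ} T.~Tao and T.~Ziegler. Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors. \emph{Discrete Anal.} 2016:13.

\bibitem{Tijdeman} R.~Tijdeman. Decomposition of the integers as a direct sum of two subsets. In \emph{Number theory (Paris, 1992--1993)}, Cambridge University Press, 1995.

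\end{thebibliography}

\end{document}
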